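\documentclass{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Liouville domains with slow volume growth are Weinstein}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize Weinstein domains among Liouville domains by a single numerical inequality. If the backward Liouville flow of a $2n$-dimensional Liouville domain expands $n$-dimensional volume at an exponential rate less than $1$, then the domain is Liouville homotopic to a Weinstein domain. Conversely, every Weinstein domain satisfies this inequality after a homotopy. The result holds in all dimensions $2n\geq 4$ and involves no stabilization. The constant $1$ is sharp, being attained by Mitsumatsu's torus bundle domains. The proof uses a new local Liouville homotopy which traps any sufficiently sparse set of flowlines.
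\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{Recognizing Weinstein domains}
A \emph{Liouville domain} is a compact manifold $W^{2n}$ with a $1$-form $\lambda$ such that $d\lambda$ is symplectic and the \emph{Liouville vector field} $X$, defined by $\iota_Xd\lambda=\lambda$, is outwardly transverse to $\partial W$. A \emph{Liouville homotopy} is a smooth path of such forms. The domain is \emph{Weinstein} if $X$ is gradient-like for a Morse function which is locally constant on $\partial W$. We write $\Phi^t\colon W\to W$, $t\geq0$, for the flow of $-X$, and call $\bigcap_t\Phi^t(W)$ the \emph{skeleton}. We always assume $n\geq2$.

Weinstein domains have symplectic handle decompositions and can be deformed to Stein domains \cite{CE}. A general Liouville domain has neither property. The examples of McDuff \cite{McD}, Geiges \cite{Gei}, Mitsumatsu \cite{Mit}, Massot--Niederkr\"uger--Wendl \cite{MNW} and Huang \cite{Hua} have homology above the middle dimension, which no Weinstein domain does. On the other hand, a Liouville flow can be chaotic while the domain is Weinstein up to homotopy. Breen and Christian \cite{BC} showed that this happens for the product of a torus bundle domain with a disk. The general problem behind their work is the following.

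\begin{question}\label{q:main}
Which Liouville flows can be made gradient-like by a Liouville homotopy?
\end{question}

The general results we know of concern domains with room to spare. Eliashberg--Gromov \cite{EG} and Eliashberg--Ogawa--Yoshiyasu \cite{EOY} proved that stabilized Liouville manifolds of the right Morse type are symplectomorphic to Weinstein manifolds. The latter authors also treat skeleta stratified by nowhere coisotropic submanifolds of codimension at least $3$, when $n\geq3$. These arguments use $h$-principles and produce flexible Weinstein structures, and they do not control the contact boundary.

\subsection{Volume growth}
The flow $\Phi^t$ has a preferred time parameter, since $(\Phi^t)^*\lambda=e^{-t}\lambda$. Its exponential growth rates are therefore well-defined numbers.

\begin{definition}
The \emph{growth rate} of a Liouville domain $(W^{2n},\lambda)$ is
\[
\gr(\lambda):=\lim_{t\to\infty}\frac1t\log\max_{x\in W}\big\|\Lambda^n\, d\Phi^t_x\big\|,
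\]
computed with any Riemannian metric.
\end{definition}

Our main result gives an answer to Question~\ref{q:main} in terms of this number.

\begin{theorem}\label{thm:main}
If $\gr(\lambda)<1$, then $(W,\lambda)$ is Liouville homotopic, relative to a neighborhood of $\partial W$, to a Weinstein domain.
\end{theorem}

The hypothesis is open in the $C^1$-topology on $X$, and it holds as soon as $\max\|\Lambda^nd\Phi^t\|<e^t$ for a single $t>0$. No separate assumption is made on the topology of $W$ or on the recurrence of $X$. Up to homotopy the hypothesis is also necessary.

\begin{corollary}\label{cor:iff}
For a Liouville domain $(W,\lambda)$ the following are equivalent.
\begin{enumerate}
\item The form $\lambda$ is Liouville homotopic to a Weinstein structure.
\item For every $\beta>0$, it is Liouville homotopic to a form with growth rate less than $\beta$.
\item It is Liouville homotopic to a form with growth rate less than $1$.
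\end{enumerate}
Thus the infimum of $\gr$ over a Liouville homotopy class never lies in $(0,1)$.
\end{corollary}

\begin{example}[Sharpness]\label{ex:sharp}
Let $M^3$ be the mapping torus of a hyperbolic automorphism of $T^2$ with positive eigenvalues. With $x_1,x_2$ linear coordinates along the eigendirections and $\theta$ a suitably scaled coordinate on the base, the forms $d\theta$, $e^\theta dx_1$ and $e^{-\theta}dx_2$ are defined on $M$. Mitsumatsu's domain is $M\times[-1,1]_y$ with
\[
\lambda=e^\theta dx_1+ye^{-\theta}dx_2,\qquad X=\partial_\theta+2y\,\partial_y.
\]
The map $\Phi^t$ multiplies the symplectic coframe $d\theta,\ e^\theta dx_1,\ dy-y\,d\theta,\ e^{-\theta}dx_2$ by $1,\ e^{-t},\ e^{-2t},\ e^t$. Hence $\gr(\lambda)=1$. The product with $D^*T^{n-2}$ again has growth rate $1$. It is homotopy equivalent to a closed $(n+1)$-manifold and so carries no Weinstein structure. Theorem~\ref{thm:main} is therefore sharp in every dimension.
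\end{example}

\subsection{The filter}
Like \cite{BC}, we simplify the flow by installing local operations in flowboxes. Let $\HH=\R^{2n-2}_w\times\R_z$ be the Heisenberg group, with its left-invariant contact form $\alpha_0=dz+\frac12\omega_0(w,dw)$. Distances and balls in $\HH$ refer to the Carnot--Carath\'eodory metric $d$ determined by the Euclidean norm of $dw$ on $\ker\alpha_0$. A \emph{trajectory} is a flowline of $-X$. A \emph{broken trajectory} is a concatenation of one or more trajectories, joined at zeros of $X$. In the flowbox $([-T,0]_s\times\HH,e^s\alpha_0)$, trajectories descend vertically from $\{s=0\}$ to $\{s=-T\}$.

\begin{theorem}\label{thm:filter}
For each $\nu<\frac{n+1}2$ there are constants $A,T_0$ with the following property. Let $T\geq T_0$ and $\eps>0$. Let $E\subset\HH$ be a finite union of balls of radius $e^{-T/2}\eps$, such that at most $e^{\nu T}$ of their centers lie in any ball of radius $\eps$. Then a \emph{filter} can be installed in $[-T,0]\times\HH$. That is, there is a Liouville homotopy of $e^s\alpha_0$, compactly supported in the product of $(-T,0)$ with the $AT\eps$-neighborhood of $E$, after which the following hold.
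\begin{enumerate}
\item\label{f:compat} (Weinstein compatibility) There are finitely many zeros, all hyperbolic. Every trajectory which remains in the flowbox converges to a zero, and there are no broken loops.
\item\label{f:trap} (Trapping) No broken trajectory runs from $\{0\}\times E$ to $\{-T\}\times\HH$.
\item\label{f:hol} (Holonomy) If a broken trajectory runs from $(0,x)$ to $(-T,y)$, then $d(x,y)\leq AT\eps$.
\end{enumerate}
\end{theorem}

The plugs of convex hypersurface theory \cite{BCHH,EP} trap everything which enters them away from the boundary. They do so with negative singularities, which a Liouville form cannot have. The blocking apparatus of \cite{BC} is a Liouville homotopy, but requires a stabilization direction. A filter uses the length of the flowbox instead. In a flowbox of length $T$ we may expand the contact form by almost $e^T$, and this suffices to trap everything outside an exponentially thin neighborhood of a periodic Legendrian complex. A small random contactomorphism moves $E$ off this neighborhood.

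The use of a barricade of local operations is proposed in \cite[Section 1.5]{BC}, following \cite{Wil,BCHH}. We fill most of the length of every orbit with flowboxes of length $T$, and divide their tops into cells of size $\eps$. The inequality $\gr(\lambda)<1$ implies that what flows \emph{out of} a cell is sparse. What flows \emph{into} a cell need not be sparse, so we cannot trap all of it. Instead we order the cells so that each receives only a sparse set from itself and its successors, and we trap that set. A surviving trajectory must then visit cells in strictly increasing order.

\subsection{Applications}
Theorem~\ref{thm:main} has a pointwise version, in the style of a pinching theorem. Let $\|\cdot\|_1$ denote the sum of the singular values of an endomorphism.

\begin{corollary}\label{cor:pinch}
Suppose that some $d\lambda$-compatible almost complex structure $J$ satisfies $\|\mathcal{L}_XJ\|_1<2n+4$ along the skeleton, with respect to the metric $d\lambda(\cdot,J\cdot)$. Then $(W,\lambda)$ is Liouville homotopic to a Weinstein domain. The constant $2n+4$ is sharp.
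\end{corollary}

In the other direction, the theorem forces a definite amount of hyperbolicity on every domain which is not Weinstein, whatever the reason for this may be.

\begin{corollary}\label{cor:lyap}
If $(W^{2n},\lambda)$ is not Liouville homotopic to a Weinstein domain, then $X$ has an ergodic invariant measure whose $n$ smallest Lyapunov exponents have sum at most $-1$.
\end{corollary}

Finally, each stabilization lowers the growth rate by exactly $\frac12$. So $W\times\D^{2k}$ is Liouville homotopic to a Weinstein domain once $k>2\gr(\lambda)-2$; compare \cite[Question 1.3]{BC}. For Mitsumatsu's domains $k=1$ suffices, which recovers the four-dimensional case of the main theorem of \cite{BC}.

We do not address whether a purely topological hypothesis can replace ours \cite[Question 1.2]{BC}. Nor do we claim that the resulting structure is unique up to Weinstein homotopy; for that question see \cite[Section 2.3]{AEN}.

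\subsection{Organization}
Section~\ref{sec:background} contains background and a covering estimate. In Section~\ref{sec:filter} we construct the filter. In Section~\ref{sec:boxes} we find the flowboxes in which filters will be installed. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proof}.

\section{Background}\label{sec:background}

\subsection{A Weinstein criterion}
A hyperbolic zero has a local Morse Lyapunov function. The following is therefore a case of \cite[Proposition 2.7]{BC}, which is adapted from \cite{BCHH}.

\begin{proposition}\label{prop:criterion}
A Liouville domain is Weinstein if its zeros are hyperbolic, every trajectory converges to a zero, and there are no broken loops.
\end{proposition}

\subsection{Holonomy}
Let $\alpha$ be a contact form with Reeb field $R$. The contact vector field $X_H$ of a function $H$ is defined by $\alpha(X_H)=H$ and $\iota_{X_H}d\alpha=(RH)\alpha-dH$. We use the following standard way of prescribing holonomy; compare \cite[Chapter 12]{CE}.

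\begin{lemma}\label{lem:holonomy}
Let $H_s$ be a family of functions with $RH_s<1$. Then $e^s(\alpha+uH_s\,ds)$, $0\leq u\leq1$, is a family of Liouville forms. For $u=1$ the trajectories are directed by $-\partial_s+X_{H_s}$.
\end{lemma}

\begin{proof}
It is enough to treat $u=1$. The differential of the form is $e^s(ds\wedge(\alpha-dH_s)+d\alpha)$, with top power $ne^{ns}(1-RH_s)\,ds\wedge\alpha\wedge(d\alpha)^{n-1}$. Its contraction with $\partial_s-X_{H_s}$ is $(1-RH_s)\,e^s(\alpha+H_s\,ds)$.
\end{proof}

\subsection{Covering by Heisenberg balls}
The product on $\HH$ is $(w,z)(w',z')=(w+w',z+z'-\frac12\omega_0(w,w'))$. The dilation $\delta_r(w,z)=(rw,r^2z)$ multiplies distances by $r$ and $\alpha_0$ by $r^2$. A ball of radius $r$ thus has volume proportional to $r^{2n}$. It follows that, for $M\geq1$, any subset of a ball of radius $Mr$ is covered by $C(n)M^{2n}$ balls of radius $r$ centered in that subset.

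The next lemma is a contact version of the estimate of Douady--Oesterl\'e \cite{DO}.

\begin{lemma}\label{lem:cover}
Let $f$ be a contact embedding of an open subset of $\HH$ into $\HH$. At a point $x$, write $f^*\alpha_0=e^{-t}\alpha_0$ and $B=df_x|_{\ker\alpha_0}$. For all sufficiently small $r$, locally uniformly in $x$, the image of the ball of radius $r$ about $x$ is covered by
\[
C(n)\,e^{(n-1)t/2}\,\|\Lambda^{n-1}B\|
\]
balls of radius $e^{-t/2}r$.
\end{lemma}

\begin{proof}
After left translations, $x=f(x)=0$. Write $f=(f_w,f_z)$. Along a horizontal ray $u\mapsto(uw,0)$ we have $f_z'=-\frac12\omega_0(f_w,f_w')=O(u^2)$, so the Taylor series of $f_z$ has no terms of degree at most $2$ in $w$ alone. Hence, as $r\to0$, the maps $\delta_{e^{t/2}/r}\circ f\circ\delta_r$ converge to $(w,z)\mapsto(Sw,z)$, where $S=e^{t/2}B$ is symplectic. The convergence is uniform on compact sets and locally uniform in $x$.

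The singular values of $S$ come in reciprocal pairs. So the image under $S$ of the Euclidean unit ball is covered by $C(n)\|\Lambda^{n-1}S\|$ Euclidean unit balls. For $(w,z)$ and $(w',z')$ in the unit ball of $\HH$, the numbers $z$, $z'$ and $\omega_0(Sw,Sw')=\omega_0(w,w')$ are bounded independently of $S$. If $|Sw-Sw'|\leq2$, the points $(Sw,z)$ and $(Sw',z')$ are therefore at bounded distance. This covers the unit neighborhood of the limiting image by $C(n)\|\Lambda^{n-1}S\|$ balls of bounded radius, and the lemma follows.
\end{proof}

\subsection{The growth rate}
The function $t\mapsto\max\|\Lambda^nd\Phi^t\|$ is submultiplicative, so the limit defining $\gr(\lambda)$ exists. It depends only on the germ of $X$ along the skeleton.

\begin{lemma}\label{lem:growth}\leavevmode
\begin{enumerate}
\item\label{g:open} If $\gr(\lambda)<\chi$, there is a constant $C_1$ such that $\|\Lambda^nd\Phi^t\|\leq C_1e^{\chi t}$ for all $t\geq0$. The same bound holds for all vector fields sufficiently $C^1$-close to $X$.
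\item\label{g:prod} The growth rate is additive under products, and equals $-\frac12$ for the standard disk $\D^2$.
\item\label{g:slow} For any $\beta>0$, a Weinstein structure can be deformed near its zeros, through Weinstein structures, to one with growth rate less than $\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{g:open}), choose $t_1$ with $\max\|\Lambda^nd\Phi^{t_1}\|<e^{\chi t_1}$. This is an open condition, and submultiplicativity gives the bound.

For (\ref{g:prod}), use compatible metrics. The singular values of $d\Phi^t$ come in pairs with product $e^{-t}$, and $\|\Lambda^nd\Phi^t\|$ is the product of the larger members of the pairs.

For (\ref{g:slow}), we use \cite[Proposition 12.12]{CE}: a Weinstein structure can be deformed near a zero so as to agree there with any local model of the same index. At a zero of index $k$ take
\[
X=\sum_{i\leq k}\big((1+b)p_i\,\partial_{p_i}-b\,q_i\,\partial_{q_i}\big)+\frac12\sum_{i>k}\big(p_i\,\partial_{p_i}+q_i\,\partial_{q_i}\big),\qquad 0<nb<\beta.
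\]
Along a segment of duration $t$ in this chart, $\|\Lambda^nd\Phi^t\|\leq e^{nbt}$. The Lyapunov function shows that each trajectory consists of boundedly many segments in such charts, separated by segments of bounded duration. Hence $\gr\leq nb$.
\end{proof}

\section{The filter and proof of Theorem~\ref{thm:filter}}\label{sec:filter}

Applying $\delta_\eps$, we may assume that $\eps=1$. Fix $0<\beta<\frac14$ so small that
\begin{equation}\label{eq:beta}
\nu<\Big(\frac{n+1}2-2\beta\Big)(1-2\beta).
\end{equation}
In this section, ``bounded'' means bounded in terms of $n$ and $\beta$.

\subsection{A periodic open book}
We use the standard open book of a prequantization bundle; see for example \cite{CDK}. Take a very ample Hermitian line bundle of constant curvature on the torus $\C^{n-1}/\Z[i]^{n-1}$. Let $(Y,\alpha)$ be the associated circle bundle with its connection form. On the universal cover of the torus, a connection is determined up to gauge by its curvature. So the universal cover of $(Y,\alpha)$ is $(\HH,\alpha_0)$, and the deck group $\Gamma$ is a cocompact group of left translations. A tilde will denote a preimage in $\HH$.

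Choose a holomorphic section $\sigma$ which is transverse to zero, and put $V=\{\sigma\neq0\}$. The function $\phi=-\log|\sigma|$ on $V$ is exhausting and strictly plurisubharmonic, and has no critical points near the divisor. Over $V$, the section identifies $Y$ with $(\R/2\pi\Z)_\theta\times V$, and
\begin{equation}\label{eq:page}
\alpha=d\theta+\mu,
\end{equation}
where $\mu$ is the Liouville form determined by $\phi$. The closure of each page $\{\theta\}\times V$ is a compact hypersurface. Its boundary is the binding, that is, the contact submanifold of $Y$ lying over the divisor. Two opposite closed pages form a smooth closed hypersurface.

Perturb $\phi$ to be Morse and apply Lemma~\ref{lem:growth}(\ref{g:slow}). This is a compactly supported Liouville homotopy of $\mu$. By Moser's argument it changes $\mu$ only by a diffeomorphism and the differential of a function, both compactly supported. We absorb these into the coordinates on $V$ and into $\theta$. Thus we may assume that \eqref{eq:page} holds with $\mu$ Weinstein and $\gr(\mu)<\beta$. We write $X_\mu$, $\Phi_V^t$, $L$ and $\phi$ for its Liouville field, backward flow, skeleton and Lyapunov function. Fix a large compact sublevel set $F\subset V$, and put
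\[
U_0=(-1,1)\times\Int F,\qquad S_\tau=(-e^{-\tau},e^{-\tau})\times\Phi_V^\tau(\Int F)\quad(\tau\geq0).
\]

\begin{lemma}\label{lem:squeeze}
For every neighborhood $U_\pi$ of $\{\pi\}\times L$, there is a contact isotopy of $Y$ whose time-one map carries $Y\setminus U_0$ into $U_\pi$.
\end{lemma}

\begin{proof}
Let $H$ be a defining function for the union of the closed pages $\theta=0$ and $\theta=\pi$. Then $X_H$ is tangent to this hypersurface and directs its characteristic foliation. It is transverse to the binding, because the binding is a contact submanifold. On the open page $\theta=0$ it equals $(\partial_\theta H)X_\mu$. For the right sign of $H$, a time map $\psi$ of $X_H$ therefore carries the closed page $\theta=0$ into $U_0$. Then $\psi^{-1}(Y\setminus U_0)$ is a compact subset of $(0,2\pi)\times V$. The contact isotopy $(\theta,w)\mapsto(\pi+e^{-t}(\theta-\pi),\Phi^t_Vw)$ eventually carries this subset into $U_\pi$. We extend it to $Y$ by cutting off its Hamiltonian.
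\end{proof}

\begin{lemma}\label{lem:thin}
The $2e^{-\tau/2}$-neighborhood of $S_\tau$ has volume at most $Ce^{-(\frac{n+1}2-2\beta)\tau}$, with $C$ independent of $\tau$.
\end{lemma}

\begin{proof}
We have $S_\tau=\Psi^\tau(U_0)$, where $\Psi^t(\theta,w)=(e^{-t}\theta,\Phi^t_Vw)$. The map $\Psi^t$ sends $\overline{U_0}$ into itself, multiplies $\alpha$ by $e^{-t}$, and acts on $\ker\alpha\cong TV$ by $d\Phi^t_V$. Since $\gr(\mu)<\beta$, Lemma~\ref{lem:cover} gives $t_1,r_1>0$ with the following property. If a subset of $\overline{U_0}$ lies in a ball of radius $r\leq r_1$, its image under $\Psi^{t_1}$ is covered by $e^{(\frac{n-1}2+2\beta)t_1}$ balls of radius $e^{-t_1/2}r$. By iteration, $S_\tau$ is covered by $Ce^{(\frac{n-1}2+2\beta)\tau}$ balls of radius $e^{-\tau/2}$. The concentric balls of three times the radius have volume $Ce^{-n\tau}$.
\end{proof}

\subsection{A box fold}
Next we trap a neighborhood of $\{\pi\}\times L$. This is the box fold of \cite{BCHH,BC}, written in coordinates in which it is nearly a product.

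\begin{lemma}\label{lem:fold}
There are a neighborhood $U_\pi$ of $\{\pi\}\times L$ and a constant $A_1$ with the following property. For each compact $Z\subset\HH$ there is a function $G$ on $[-1,0]\times\HH$, compactly supported in the product of $(-1,0)$ with the $A_1$-neighborhood of $Z$, such that $e^s\alpha_0+dG$ satisfies property (\ref{f:compat}) of Theorem~\ref{thm:filter}. Moreover, if a broken trajectory runs from $(0,x)$ to $(-1,y)$, then $d(x,y)\leq A_1$ and $x\notin Z\cap\tilde U_\pi$.
\end{lemma}

\begin{proof}
\emph{Step 1: The planar fold.} On the rectangle $[e^{-1},1]_p\times[\pi-1,\pi+1]_\theta$, choose a function $g$ with small support in the interior, such that the Liouville field $X^g$ of $p\,d\theta+dg$ is radial near some point. After a generic perturbation its zeros are nondegenerate, and one of them is a source. The flow expands area, so each zero is a hyperbolic source or saddle, and there are no closed orbits or broken loops. By the Poincar\'e--Bendixson theorem, a half-orbit which stays in the rectangle converges to a zero.

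The unstable manifold of the source is open, while the stable manifolds of the saddles have measure zero. So the former meets $\{p=1\}$ in a set containing an open interval $I$. Translating $g$, we arrange that $\pi\in I$. Replacing $g$ by $\kappa\, g(p,\pi+(\theta-\pi)/\kappa)$ with $0<\kappa<1$ conjugates $X^g$, so we may take $|g|$ as small as we like.

\emph{Step 2: The product.} Identify $V$ with the page $\theta=\pi$. For $-1\leq s\leq0$ and $|\theta-\pi|\leq1$, use the coordinates $p=e^s$, $\theta$, and $v=\Phi_V^{-s}(w)\in\tilde V$. Since $\mu(X_\mu)=0$, we have $e^s\alpha_0=p\,d\theta+\mu$ in these coordinates. They are valid for all $v\in\tilde F_1$, where $F_j:=\Phi_V^j(F)$.

Fix small disjoint closed balls in $F_2$ about the zeros of $X_\mu$. Choose finitely many nonnegative functions, supported in evenly covered open subsets of $\Int F_1$, whose sum is at most $1$ and equals $1$ near $F_2$. We require each to be identically $0$ or $1$ on each ball. Let $\eta$ be any finite sum of distinct lifts of these functions, and put $G=g(p,\theta)\,\eta(v)$. The new Liouville field is
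\[
X^{\eta(v)g}+\big(X_\mu+g\,\xi_\eta\big),\qquad\text{where }\iota_{\xi_\eta}d\mu=d\eta.
\]
The field $\xi_\eta$ is bounded independently of $\eta$, and vanishes on the lifted balls and outside $\Int\tilde F_1$. Take $|g|$ so small that $d\phi(X_\mu+g\xi_\eta)$ has a positive lower bound on $\tilde F_1$ outside the lifted balls, uniformly in $\eta$.

\emph{Step 3: Dynamics.} Along a trajectory, $\phi(v)$ strictly decreases unless $v$ is a zero of $X_\mu$. Near such a zero, the field is the product of $X_\mu$ with $p\,\partial_p$ or with $X^g$. Together with Step 1, this gives property (\ref{f:compat}).

A broken trajectory is unperturbed until $v$ enters $\tilde F_1$, and afterwards $v$ stays in $\tilde F_1$. From then on, the part of the path of $v$ outside the lifted balls has bounded length, since $\phi$ is bounded on $F_1$. The lifted balls have bounded size and are uniformly separated. So the path of $v$ has diameter at most some constant $A_0$. Also $w$ stays at bounded distance from $v$, and $\theta$ stays in $[\pi-1,\pi+1]$. This bounds $d(x,y)$.

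Put $U_\pi=I\times\Int F_2$. Let $\eta$ be the sum of those lifts whose supports come within distance $A_0+1$ of the projection of $Z\cap\tilde U_\pi$ to $\tilde V$. Along a broken trajectory starting in $\{0\}\times(Z\cap\tilde U_\pi)$, the point $v$ then stays in $\tilde F_2$, and $\eta=1$ near it. So $(p,\theta)$ converges to the source of $X^g$ and never leaves it. Such a trajectory does not reach $\{s=-1\}$.
\end{proof}

\subsection{The standard filter}

\begin{proposition}\label{prop:standard}
There is a constant $A_2$ such that the following holds for large $T$. Let $\tau=(1-2\beta)T$, and let $Z\subset\HH$ be compact and disjoint from $\tilde S_\tau$. Then the conclusions of Theorem~\ref{thm:filter} hold with $E=Z$, $\eps=1$ and $A=A_2$, for a homotopy supported in $\{-T+1<s<-1\}$.
\end{proposition}

\begin{proof}
Choose three disjoint intervals in $(-T+1,-1)$. From top to bottom, their lengths are $(1-\beta)T$, $\beta T/2$ and $1$.

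Let $H=h(\theta)h_V(w)$ on $Y$. Here $|h'|\leq1$ and $h(\theta)=\theta$ on $[-1,1]$, while $h_V\colon V\to[0,1]$ is compactly supported and equals $1$ on $F$. Then $RH\leq1$, and $X_H=\theta\,\partial_\theta+X_\mu$ on $U_0$. The time-$\tau$ map of $X_H$ sends $S_\tau$ onto $U_0$, and hence $Y\setminus S_\tau$ onto $Y\setminus U_0$. Since $(1-\beta)^2>1-2\beta$, there is a function $0\leq a(s)\leq1-\beta$, supported in the first interval, with integral $\tau$. On that interval set $H_s=a(s)H$.

On the second interval, let $H_s$ generate the isotopy of Lemma~\ref{lem:squeeze} as $s$ decreases, with $U_\pi$ taken from Lemma~\ref{lem:fold}. This isotopy does not depend on $T$, so we may take $\|H_s\|_{C^1}=O(1/T)$ there.

Lift $H_s$ to $\HH$ and multiply it by a cutoff function. We take the cutoff to equal $1$ on the $CT$-neighborhood of $Z$, to vanish outside the $C'T$-neighborhood, and to have gradient $O(1/T)$ in a left-invariant Riemannian metric. For large $T$ the product satisfies the hypothesis of Lemma~\ref{lem:holonomy}. Its contact vector field is bounded, so the resulting holonomy moves points a distance $O(T)$. For $C$ large, trajectories starting in $Z$ do not see the cutoff. They therefore reach the third interval in a compact subset $Z'$ of $\tilde U_\pi$.

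On the third interval, apply Lemma~\ref{lem:fold} to $Z'$, using the linear homotopy from $0$ to $dG$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:filter}}
It remains to move $E$ off $\tilde S_\tau$. We use the Lov\'asz local lemma \cite{EL}. It says that finitely many events can be simultaneously avoided if each has probability at most $\frac1{4m}$ and is independent of the collection of all but $m\geq1$ of the others.

Let $\Delta$ be a bounded fundamental domain for $\Gamma$. Choose compactly supported functions $H_1,\dots,H_{2n-1}$ which equal $w_1,\dots,w_{2n-2},1$ near $\overline\Delta$. Their contact vector fields form a frame near $\overline\Delta$. Let $a_\gamma\in[-a_0,a_0]^{2n-1}$, $\gamma\in\Gamma$, be independent and uniformly distributed. Let $f$ be the time-one map of the contact Hamiltonian
\[
\sum_{\gamma\in\Gamma}\sum_{j}a_{\gamma,j}\,H_j\circ\gamma^{-1},
\]
and write $f^*\alpha_0=e^u\alpha_0$. We fix $a_0>0$ so small that the following hold for all values of the parameters.
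\begin{itemize}
\item The map $f$ is $2$-Lipschitz, the isotopy moves points a distance at most $1$, and $|u|<1$.
\item For $x\in\gamma\Delta$ and fixed $a_{\gamma'}$, $\gamma'\neq\gamma$, the map $a_\gamma\mapsto f(x)$ is an embedding with Jacobian bounded below.
\end{itemize}
The second condition can be arranged because the derivative of this map differs by $O(a_0)$ from the translated frame at $x$. Thus $f(x)$ has bounded probability density, and it depends only on the $a_{\gamma'}$ with $\gamma'\Delta$ at bounded distance from $x$.

For each $\gamma$, consider the event that $f$ sends some center of $E$ in $\gamma\Delta$ to within $2e^{-T/2}$ of $\tilde S_\tau$. By Lemma~\ref{lem:thin}, its probability is at most
\[
C\,e^{\nu T}\,e^{-(\frac{n+1}2-2\beta)(1-2\beta)T}.
\]
By \eqref{eq:beta}, this tends to $0$ as $T\to\infty$. Only finitely many of these events are nonempty, and each shares parameters with boundedly many others. So for large $T$ there is a choice of $f$ with $f(\overline E)\cap\tilde S_\tau=\emptyset$.

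Apply Proposition~\ref{prop:standard} to $Z=f(\overline E)$, and pull the homotopy back by $(s,x)\mapsto(s-u(x),f(x))$. This map preserves $e^s\alpha_0$, and it changes $s$ and $x$ by at most $1$. The result is the required filter.\qed

\section{Long flowboxes}\label{sec:boxes}

Fix an integer $T\geq4$, a number $0<\eta<1$, and $N\geq10$ with $(T+2)/(N-1)\leq\eta/4$. We seek disjoint flowboxes of length $T$ in which every orbit spends all but a fraction $\eta$ of its time. Zeros and short closed orbits cannot meet such flowboxes, and near them we will use a self-similar family.

\subsection{Special orbits}
A \emph{special orbit} is a zero of $X$ or a closed orbit of period at most $6N$. A \emph{linear} Liouville form $\lambda_B$ on a symplectic vector space is one whose Liouville field is $w\mapsto Bw$. We require the eigenvalues of $B$ to have nonzero real part. We use two models $(M_\gamma,\lambda_\gamma)$ for a special orbit $\gamma$.
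\begin{itemize}
\item For a zero, $M_\gamma=\R^{2n}$ and $\lambda_\gamma=\lambda_B$, where $B$ has simple eigenvalues.
\item For a closed orbit of period $\ell$,
\[
M_\gamma=(\R_\theta\times\R_z\times\R^{2n-2}_w)\big/(\theta+\ell,z,w)\sim(\theta,z,\iota w),\qquad \lambda_\gamma=dz-z\,d\theta+\lambda_B,
\]
where $\iota$ is a linear symplectic involution commuting with $B$. Here $X=\partial_\theta+z\,\partial_z+Bw$ and $\gamma=\{z=0,\,w=0\}$.
\end{itemize}

\begin{lemma}\label{lem:normal}
After a Liouville homotopy supported in $\Int W$, which changes $\lambda$ and $X$ arbitrarily little in the $C^1$-topology, there are only countably many closed orbits and finitely many special orbits. Moreover, $\lambda$ agrees near each special orbit with one of the models.
\end{lemma}

\begin{proof}
At a zero, the linearization of $X$ is $\frac12$ plus a Hamiltonian matrix, which can be varied freely by adding an exact form. On a closed orbit of period $\ell$, the linear return map multiplies the contact form by $e^\ell$ and acts on the contact plane by $e^{\ell/2}$ times a symplectic matrix. By Lemma~\ref{lem:holonomy} we can compose the return map with any small contact isotopy, and so vary both its value at a point and this matrix freely. The usual proof of the Kupka--Smale theorem \cite[Chapter 3]{PdM} therefore makes all zeros and closed orbits hyperbolic, with simple eigenvalues. There are then finitely many special orbits, and a sufficiently $C^1$-small perturbation creates no others.

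In a Darboux chart at a zero, $\lambda=\lambda_B+dh$, with $h$ vanishing to third order. On a special closed orbit, the time-$\ell$ derivative of the flow of $X$ has simple eigenvalues $1$ and $e^\ell$, whose eigenvectors span a symplectic plane. On the symplectic complement it has simple spectrum, and so can be written as $\iota\, e^{\ell B}$. Here $\iota$ is $-1$ on the eigenspaces with negative eigenvalue and $1$ on the others. Thus the linearized flow along the orbit is symplectically conjugate to that of a model. Extend the conjugacy by the isotropic neighborhood theorem. Then $\lambda-\lambda_\gamma$ is closed and has zero $1$-jet along $\gamma$, so again it equals $dh$ with $h$ vanishing to third order.

In both cases, cut $h$ off in a small neighborhood of $\gamma$. This changes $h$ by a $C^2$-small amount. No other closed orbit is contained in a model neighborhood. So a second Kupka--Smale perturbation, supported away from smaller model neighborhoods, makes all closed orbits hyperbolic again, and hence countable in number.
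\end{proof}

From now on $\lambda$ is as in Lemma~\ref{lem:normal}. Each model has dilations $\delta_r$, which multiply $w$ by $r$ and $z$ by $r^2$. They satisfy $\delta_r^*\lambda_\gamma=r^2\lambda_\gamma$ and commute with the flow. Write $w=w_++w_-$, where $\Phi^t$ expands $w_+$ and contracts $w_-$. Using $\iota$-invariant Euclidean norms adapted to $B$, put
\[
\|x\|^4=|w_+|^4+|w_-|^4+z^2,\qquad Q=|w_+|^4-|w_-|^4-z^2,
\]
omitting $z$ in the case of a zero. Along trajectories in the model,
\begin{equation}\label{eq:Q}
\frac{dQ}{dt}\geq c\,\|x\|^4\qquad\text{and}\qquad\Big|\frac{d}{dt}\log\|x\|\Big|\leq C,
\end{equation}
for positive constants $c$ and $C$.

\subsection{Tops}
Fix a metric compatible with $d\lambda$. Where $X\neq0$, give the symplectic bundle $\xi=\ker\lambda/\R X$ the quotient metric. The flow induces maps $B^t\colon\xi_x\to\xi_{\Phi^tx}$. Wedging with $X$ shows that
\begin{equation}\label{eq:poincare}
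\|\Lambda^{n-1}B^t\|\leq\frac{|X(x)|}{|X(\Phi^tx)|}\,\|\Lambda^nd\Phi^t_x\|.
\end{equation}

\begin{definition}
A \emph{top} is a hypersurface $O$ transverse to $X$, together with an identification of $(O,\lambda|_O)$ with a bounded open subset of $(\HH,\alpha_0)$. We require that the induced maps $\ker\alpha_0\to\xi$ be $2$-bi-Lipschitz and that $|X|$ vary by a factor of at most $2$ on $O$. The \emph{box} of $O$ is $\Phi^{[0,T)}(O)$.
\end{definition}

By Darboux's theorem, followed by a linear symplectic change of $w$, each point of a transverse hypersurface has a neighborhood which is a top. The constants $2$ can be taken as close to $1$ as we wish. An embedded box is identified with $((-T,0]\times O,e^s\alpha_0)$.

In a model, $\xi$ has a metric which $\delta_r$ multiplies by $r$, and whose ratio to the given metric tends to $1$ at $\gamma$. For a zero, use the constant metric on $\R^{2n}$. For a closed orbit, identify $\xi$ with $\ker\lambda\cap\ker d\theta\cong\R^{2n-2}_w$ and use the metric along $\gamma$. So if $O\subset M_\gamma\setminus\gamma$ is a sufficiently small top for this metric, then $\delta_r(O)$ is a top in $W$ for all small $r$. Its chart is obtained by conjugating with the dilation of $\HH$.

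\subsection{A Rokhlin lemma}
The next lemma uses the marker and small boundary arguments of topological dynamics; compare \cite{Lin}. We apply it in the completion of $W$ and in the closed manifolds $(M_\gamma\setminus\gamma)/\delta_r$. In the latter, a top means the image of a small top in $M_\gamma\setminus\gamma$.

\begin{lemma}\label{lem:rokhlin}
Suppose that the flow has countably many closed orbits, and let $K$ be a compact set which meets no zero and no closed orbit of period at most $6N$. Then there are finitely many tops with disjoint embedded boxes, and a constant $C$, such that every orbit segment of duration $t$ satisfies
\[
T\cdot\#\{\text{crossings of tops}\}\ \geq\ (\text{time spent in }K)-\tfrac\eta4\,t-C.
\]
The boxes may be taken in any neighborhood of $\Phi^{[-7N,7N]}(K)$.
\end{lemma}

\begin{proof}
Choose closed transverse disks $\Delta_1,\dots,\Delta_m$ through points of $\Phi^{[-3N,3N]}(K)$, such that the sets $\Phi^{(-1,1)}(\Int\Delta_i)$ cover $\Phi^{[-3N,3N]}(K)$. They need not be disjoint. We take them so small that the following hold.
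\begin{itemize}
\item Each $\Phi^{lT}(\Delta_i)$ with $0\leq lT\leq3N$ lies in a top.
\item No $\Delta_i$ returns to itself within time $3N$.
\item Each set $\{t\in[-3N,3N]:\Phi^t(\Delta_i)\cap\Delta_j\neq\emptyset\}$ has diameter less than $1$.
\end{itemize}
The last two conditions use the absence of periods at most $6N$. When the set in the third condition is nonempty, choose an element $t_{ij}$ of it.

The $2n$-tuples of distinct points of $\bigsqcup\Delta_i$ which lie on a common orbit are contained in countably many manifolds of dimension $2n-1$. By multijet transversality, we may perturb the boundaries $\partial\Delta_i$ so that each orbit contains at most $2n-1$ points of $\bigsqcup\partial\Delta_i$, and the countably many closed orbits contain none.

We mark points by induction on $j$. A point $y\in\Delta_j$ is \emph{marked} unless $y=\Phi^tx$ for some $|t|\leq3N$ and some marked $x\in\Delta_i$ with $i<j$ and $|t_{ij}|\leq N$. Along an orbit, marked points are at least $N-1$ apart. Every crossing of a disk is within time $N+1$ of a marked point. So each time at which the orbit is in $K$ lies between two consecutive marked points which are at most $2N+4$ apart.

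For $0<t_{ij}\leq2N+5$, consider the marked points of $\Delta_i$ whose next marked point lies in $\Delta_j$ and is reached within time $3N$. Let $O_{ij}$ be the interior of this set. Our tops are
\[
\Phi^{lT}(O_{ij}),\qquad 0\leq l<\lfloor(t_{ij}-1)/T\rfloor.
\]
Their boxes end before the next marked point, so they are embedded and disjoint.

In these rules, the actual times differ from the $t_{ij}$ by less than $1$, so the threshold $3N$ is never attained. The rules therefore give the same result for all nearby orbits, unless the orbit meets some $\partial\Delta_k$ within time $3N(m+1)$. Hence, with a bounded number of exceptions on each orbit, every gap of length at most $2N+4$ between consecutive marked points begins in some $O_{ij}$. Boxes fill such a gap except for time at most $T+2\leq\frac\eta4(N-1)$. Summing over the gaps proves the inequality.
\end{proof}

\subsection{The barricade}

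\begin{proposition}\label{prop:barricade}
There are $r\in(0,1)$, $T_*\geq T$, and a family of tops $O$ with disjoint embedded boxes in $\Int W$, each containing compact sets $D$ and $D'\subset\Int D$, such that the following hold.
\begin{enumerate}
\item (Self-similarity) The family consists of finitely many \emph{outer} tops and, for each special orbit, the images of finitely many tops in its model neighborhood under $\delta_{r^k}$, $k\geq0$. These images are the \emph{inner} tops of \emph{level} $k$. The sets $D$ and $D'$ are compatible with the dilations.
\item\label{b:full} (Fullness) Every orbit segment of duration $T_*$ in $W$, other than a segment of a special orbit, crosses $\bigcup\Int D'$ at no fewer than $(1-\eta)T_*/T$ interior times.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Inner tops.} By \eqref{eq:Q}, for small $r$ the flow on $(M_\gamma\setminus\gamma)/\delta_r$ has no zeros and no closed orbits of period at most $6N$. Its closed orbits come from solutions of $\Phi^tx=\delta_{r^k}x$ with $k\neq0$. Outside a countable set of values of $r$, there are no solutions if $\gamma$ is a closed orbit, and the only solutions are real eigenvectors of $B$ if $\gamma$ is a zero. Fix one such $r$ for all $\gamma$.

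Apply Lemma~\ref{lem:rokhlin} with $K$ the whole quotient, and choose a lift of each top to $M_\gamma$. We keep the images of these lifts under $\delta_{r^k}$ for $k\geq k_*$ and discard the others. Levels are counted from $k_*$, which is a large integer to be chosen. Put $\rho=r^{k_*}$. For some $M$ independent of $k_*$, the retained boxes lie in $\{\|x\|<M\rho\}$ and the discarded boxes lie in $\{\|x\|>\rho/M\}$.

\emph{Step 2: Outer tops.} Apply Lemma~\ref{lem:rokhlin} to
\[
K=\Phi^{8N}(W)\setminus\bigcup_\gamma\{\|x\|<M'\rho\}.
\]
By \eqref{eq:Q}, we can choose $M'$, independently of $k_*$, so that these boxes miss the inner ones.

\emph{Step 3: Counting crossings.} Consider an orbit segment of duration $t$. A \emph{visit} is a maximal subsegment in a fixed model neighborhood which meets $\{\|x\|<M'\rho\}$. Let $I$ be the part of a visit between its first and last times in the closure of this set. On $I$ we have $|Q|\leq(M'\rho)^4$, since $Q$ is increasing. By \eqref{eq:Q}, $I$ spends a bounded time in $\{\|x\|>\rho/M\}$, and so it crosses boundedly many discarded tops. Hence $I$ crosses at least $((1-\frac\eta4)|I|-C')/T$ inner tops, with $C'$ independent of $k_*$.

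Every visit other than the first and the last has duration at least $4C'/\eta$ if $k_*$ is large, again by \eqref{eq:Q}. Outside the intervals $I$, the segment lies in $K$ except for an initial time of at most $8N$. Adding the outer and inner crossings gives
\[
T\cdot\#\{\text{crossings}\}\geq(1-\tfrac{3\eta}4)\,t-C''.
\]
For large $T_*$ this proves (\ref{b:full}) with the tops in place of the sets $\Int D'$.

Up to the dilations $\delta_{r^k}$, the segments of duration $T_*$ in question range over a compact set. Each has a neighborhood in which its interior crossings persist and stay in compact subsets of the tops. A finite subcover provides the sets $D'$, and we let $D$ be a compact neighborhood of $D'$.
\end{proof}

\section{Domains with slow volume growth are Weinstein}\label{sec:proof}

We now prove Theorem~\ref{thm:main}.

\subsection{Choosing parameters}\label{subsec:param}
The order of the choices matters.

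\begin{enumerate}
\item Choose $\max(\gr(\lambda),0)<\chi<1$, and let $C_1$ be given by Lemma~\ref{lem:growth}(\ref{g:open}). Choose
\[
\nu_0=\frac{n-1}2+\chi<\nu_1<\nu_2<\nu_3<\frac{n+1}2,
\]
and define $\eta$ by $(1-\eta)\nu_2=\nu_1$. Let $A$ and $T_0$ be given by Theorem~\ref{thm:filter} for $\nu=\nu_3$.

\item Choose an integer $T\geq\max(T_0,4)$ so large that
\begin{equation}\label{eq:T}
C_2\,T^{2n}\sum_{m\geq T}e^{-(\nu_1-\nu_0)m}\leq\frac18\qquad\text{and}\qquad C_3\,e^{\nu_2T}\leq e^{\nu_3T}.
\end{equation}
The constants $C_2=C_2(n,A,C_1)$ and $C_3=C_3(n)$ appear below.

\item Apply Lemma~\ref{lem:normal}, keeping the bound $\|\Lambda^nd\Phi^t\|\leq C_1e^{\chi t}$. We take the new compatible metric within a factor of $2$ of the old one, and absorb this factor into $C_2$. Then apply Proposition~\ref{prop:barricade}.

\item Choose $k_1$ with the following property, using \eqref{eq:Q}. An orbit segment of duration at most $T_*$ which meets an inner top of level $k\geq k_1$ stays in the model neighborhood, and meets only inner tops whose levels differ from $k$ by less than $k_1$.

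\item Choose $\eps_0>0$ small, then an integer $k_0\geq6k_1$ large, and put $\eps=\eps_0r^{k_0}$.
\end{enumerate}

The outer tops and the inner tops of level at most $k_0$ are called \emph{active}. If an active inner top is dilated back to level $0$, a ball of radius $\eps$ becomes a ball of radius at most $\eps_0$. Up to dilation there are only finitely many tops, and a compact set of orbit segments of duration at most $T_*$. So every requirement below that $\eps$ be small relative to the active tops is met by taking $\eps_0$ small, \emph{independently of $k_0$}.

\subsection{The transition graph}
In the compact set $D$ of each active top, choose a maximal $\eps$-separated set of \emph{centers}. Partition $D$ into \emph{cells}, one for each center, each lying within distance $\eps$ of its center. A ball of radius $\eps$ meets at most $C_3(n)$ cells. A cell is \emph{central} if it meets $D'$. It is \emph{low} if it lies in an inner top of level greater than $k_0-k_1$. For a cell $c$, let $c^+$ be the ball of radius $(AT+1)\eps$ about its center, and let $\zeta(c)$ be the value of $|X|$ at its center. For small $\eps_0$, each $c^+$ lies in its top, and the $(AT+1)\eps$-neighborhood of each central cell lies in $\Int D$.

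For $x$ in a top, let $P(x)$ be the next point at which the orbit of $x$ meets one of the sets $D$, active or not. It is reached after a time $t(x)\in[T,T_*]$.

We define a finite directed graph whose vertices are the cells. Loops and multiple edges are allowed. Each edge ending at $c$ will be a ball of radius $e^{-T/2}\eps$ centered in $c$.
\begin{itemize}
\item For cells $c',c$ and an integer $m\geq T$, cover the set
\[
c\cap\{P(x): x\in c'^+,\ m\leq t(x)<m+1\}
\]
by as few such balls as possible. These are the \emph{regular edges} from $c'$ to $c$ of \emph{duration} $m$.
\item Let $c',c$ be low cells near the same special orbit, and suppose that $Q(y)\geq Q(\Phi^1x)$ for some $x\in c'^+$ and $y\in c$. Cover all of $c$ by as few such balls as possible. These are the \emph{deep edges} from $c'$ to $c$.
\end{itemize}
Deep edges will account for trajectories which pass too close to a special orbit to be filtered.

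\begin{lemma}\label{lem:out}
For small $\eps_0$, every cell $c'$ and every $m$ satisfy
\[
\sum_{c'\to c}\frac{\zeta(c)}{\zeta(c')}\leq C_2\,T^{2n}e^{\nu_0m},
\]
where the sum is over the regular edges of duration $m$ starting at $c'$.
\end{lemma}

\begin{proof}
Suppose there is such an edge. For small $\eps_0$, the orbit of the center of $c'$ then crosses the top of its target near $D$, at a time $t\in(m-1,m+2)$. There is only one crossing of a top in this time interval, since $T\geq4$. So all the edges in the sum end in one top, and the sets which they cover lie in the image of $c'^+$ under a single holonomy map $f$ of the flow.

At the center of $c'$ we have $f^*\alpha_0=e^{-t}\alpha_0$. By \eqref{eq:poincare} and the definition of a top, the restriction $B$ of $df$ to $\ker\alpha_0$ satisfies
\[
\|\Lambda^{n-1}B\|\leq C(n)\,C_1\,e^{\chi t}\,\zeta(c')/\zeta(c)
\]
for any cell $c$ in the target top. By Lemma~\ref{lem:cover}, $f(c'^+)$ is covered by $C(n)C_1e^{\nu_0t}\zeta(c')/\zeta(c)$ balls of radius $e^{-t/2}(AT+1)\eps$. Since $t\geq T$, each is covered by $C(n)(AT+1)^{2n}$ balls of radius $e^{-T/2}\eps$. Each of those meets at most $C_3$ cells, and moving the centers into the cells costs another factor $C(n)$.
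\end{proof}

\begin{lemma}\label{lem:central}
For small $\eps_0$, if a path of regular edges has durations $m_1,\dots,m_k$, and $j$ of its edges end at central cells, then
\[
jT\geq(1-\eta)(m_1+\dots+m_k-T_*).
\]
\end{lemma}

\begin{proof}
Each edge comes from an orbit segment running from a point $x\in c'^+$ to $P(x)\in c$. Concatenating these gives a pseudo-orbit of duration at least $\sum m_i$. Its jumps occur within tops, have size at most $(AT+2)\eps$, and are at least time $T$ apart. Divide it into windows of duration $T_*$ and a shorter remainder.

Each window contains boundedly many jumps. As $\eps_0\to0$ it therefore becomes uniformly close to a true orbit segment, after dilating back if it is near a special orbit. By Proposition~\ref{prop:barricade}(\ref{b:full}) and compactness, for small $\eps_0$ each window crosses $\bigcup D'$ at least $(1-\eta)T_*/T$ times. By the definition of $P$, each such crossing is the end of an edge, and that edge ends at a central cell.
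\end{proof}

\begin{lemma}\label{lem:deep}
For small $\eps_0$ there is a constant $q_0$, independent of $k_0$, such that a path of $k$ edges contains at most $q_0(1+k/k_0)$ deep edges.
\end{lemma}

\begin{proof}
A \emph{run} is a maximal subpath whose cells lie in inner tops of level at least $k_1$. All the cells of a run belong to the same special orbit. For each edge $c'\to c$ of a run there are $x\in c'^+$ and $y\in c$ with $Q(y)\geq Q(\Phi^1x)$. If $c'$ has level $l$, then \eqref{eq:Q} gives $Q(y)-Q(x)\geq b\,r^{4l}$ for a constant $b>0$. The levels of $c'$ and $c$ differ by less than $k_1$. So for small $\eps_0$, the oscillation of $Q$ on each of $c'^+$ and $c^+$ is at most $\frac14b\,r^{4l}$. The value of $Q$ at the centers therefore increases by at least $\frac12b\,r^{4l}$ along the edge.

On low cells $|Q|$ is at most a constant times $r^{4k_0}$. Hence a run contains a bounded number of low cells, and so a bounded number of deep edges. A run which does not end the path ends at a level less than $2k_1$. If it also contains a low cell, it has at least $(k_0-3k_1)/k_1\geq k_0/2k_1$ edges. The lemma follows.
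\end{proof}

We now fix $\eps_0$.

\subsection{Ordering the cells}
The following argument is a weighted form of the bound of the acyclic chromatic number of a directed graph by its spectral radius \cite{Moh}.

\begin{proposition}\label{prop:order}
For large $k_0$, the cells can be enumerated $c_1,c_2,\dots$ so that, for each $i$, the number of edges $c_j\to c_i$ with $j\geq i$ is at most $e^{\nu_2T}$ if $c_i$ is central, and is zero otherwise.
\end{proposition}

\begin{proof}
Give an edge $e$ the weight $u(e)=e^{-\nu_2T}$ if it ends at a central cell, and $u(e)=1$ otherwise. It suffices to show that every nonempty set $\mathcal S$ of cells contains a cell which receives total weight less than $1$ from $\mathcal S$. We can then remove such cells one at a time, starting from the set of all cells.

Suppose that $\mathcal S$ contains no such cell. Extending paths backwards one edge at a time within $\mathcal S$, we find that
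\begin{equation}\label{eq:lower}
\sum_{\text{paths }e_1\cdots e_k}u(e_1)\cdots u(e_k)\geq1\qquad\text{for every }k.
\end{equation}

Define a second weight on edges $e\colon c'\to c$ by
\[
v(e)=\begin{cases}e^{-\nu_1m}\,\zeta(c)/\zeta(c')&\text{if $e$ is regular of duration }m,\\ v_0\,\zeta(c)/\zeta(c')&\text{if $e$ is deep.}\end{cases}
\]
By self-similarity, the number of deep edges and the ratios $\zeta(c)/\zeta(c')$ along them are bounded independently of $k_0$. So we can choose $v_0\in(0,1)$, independently of $k_0$, such that the deep edges have total $v$-weight at most $\frac18$. By Lemma~\ref{lem:out} and \eqref{eq:T}, the edges leaving any cell then have total $v$-weight at most $\frac14$.

Consider a path $e_1\cdots e_k$ from $c'$ to $c$ with $q$ deep edges. Apply Lemma~\ref{lem:central} to the $q+1$ regular paths into which they divide it. Since $(1-\eta)\nu_2=\nu_1$, we obtain
\[
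\prod_iu(e_i)\leq e^{\nu_1T_*(q+1)}\,v_0^{-q}\,\frac{\zeta(c')}{\zeta(c)}\prod_iv(e_i).
\]
By Lemma~\ref{lem:deep}, for large $k_0$ the factor in front of the last product is at most $C\cdot2^k$, with $C$ independent of the path. The sum in \eqref{eq:lower} is thus at most $C\cdot\#\{\text{cells}\}\cdot2^k4^{-k}$. For large $k$ this is a contradiction.
\end{proof}

We now fix $k_0$ and such an enumeration.

\subsection{The Liouville homotopy}
For each active top $O$, let $E_O$ be the union of all edges $c_j\to c_i$ with $c_i\subset O$ and $j\geq i$, regarded as balls in $O$. Their centers lie in central cells. By \eqref{eq:T}, a ball of radius $\eps$ contains at most $C_3e^{\nu_2T}\leq e^{\nu_3T}$ of these centers. We use Theorem~\ref{thm:filter} to install a filter for $E_O$ in the box of $O$. It is supported in $\Phi^{(0,T)}(\Int D)$.

It remains to break the special closed orbits. In the model of such an orbit $\gamma$, add to $\lambda$ the exact form
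\[
-d\big(b(\theta)\,z\,h(z,w)\big),
\]
by a linear homotopy. Here $|b'|<1$, and $1-b$ has exactly two zeros on $\R/\ell\Z$, both nondegenerate. The function $0\leq h\leq1$ is an $\iota$-invariant cutoff which equals $1$ near $\gamma$. The new Liouville field has $\dot z=(1+b'h)z$, and on $\{z=0\}$ it still has $\dot w=Bw$. So every compact invariant set of the modified model lies in $\gamma$. Near $\gamma$ the field is
\[
(1-b)\,\partial_\theta+(1+b')\,z\,\partial_z+Bw.
\]
The modified model therefore has two zeros, both hyperbolic. It has no broken loops, and each of its bounded trajectories converges to a zero. The model of a zero also has these last two properties.

We take the support of $h$ so small that it misses $\Phi^{[-T_*,T_*]}(O)$ for every active top $O$, and that
\begin{equation}\label{eq:small}
2\sup_{\operatorname{supp}h}|Q|<Q(\Phi^Tx)-Q(\Phi^1x)
\end{equation}
for all $x$ in the active inner tops of $\gamma$.

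Let $\lambda'$ be the resulting form. It is Liouville homotopic to $\lambda$ relative to a neighborhood of $\partial W$. The symbols $\Phi$ and $P$ continue to refer to the flow before the modifications of this subsection.

\subsection{Verifying the Weinstein criteria}
All zeros of $\lambda'$ are hyperbolic. We say that a broken trajectory of $\lambda'$ \emph{passes through} a cell if it meets that cell and then reaches the bottom of the corresponding box.

We first record an observation. Consider a piece of a broken trajectory which avoids the sets $\Phi^{[0,T)}(D)$ of the active tops. By Proposition~\ref{prop:barricade}(\ref{b:full}), each of its segments of duration $T_*$ meets an inactive top, a special orbit, or the support of some $h$. If the piece has duration at least $T_*$, or meets one of these sets, it therefore stays in a compact part of a single model neighborhood. There it follows the model flow, as modified above.

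\begin{lemma}\label{lem:increase}
If a broken trajectory of $\lambda'$ passes through $c_j$ and next passes through $c_i$, then $j<i$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:filter}(\ref{f:hol}), the trajectory leaves the first box at $\Phi^Tx$ for some $x\in c_j^+$. It then follows the unperturbed flow to $P(x)$. Let $y$ be the point at which it meets $c_i$. We claim that $y$ lies in an edge $c_j\to c_i$.

If $P(x)$ lies in an active top, then $y=P(x)$, and $y$ lies in a regular edge.

Otherwise $P(x)$ lies in a top of level greater than $k_0$, so $c_j$ is low. By the observation above, the trajectory stays in one model neighborhood until it reaches $y$. Within time $T_*$ before reaching $y$ it crosses an inactive top, so $c_i$ is also low. The function $Q$ increases along the trajectory outside the support of $h$. By \eqref{eq:small}, $Q(y)\geq Q(\Phi^1x)$. So $y$ lies in a deep edge, and the claim holds.

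If $j\geq i$, then $y\in E_O$, where $O$ is the top containing $c_i$. By Theorem~\ref{thm:filter}(\ref{f:trap}), the trajectory cannot pass through $c_i$.
\end{proof}

\subsubsection{The critical points criterion}
There are finitely many cells, so by Lemma~\ref{lem:increase} a trajectory passes through cells only finitely many times. Afterwards there are two possibilities. It may remain in one active box, in which case it converges to a zero by Theorem~\ref{thm:filter}(\ref{f:compat}). Otherwise, by the observation, it is eventually a bounded trajectory of one model, and again it converges to a zero.

\subsubsection{The broken loops criterion}
A broken loop which meets a cell passes through it, since it must leave the box in order to return to the top. Going around the loop twice contradicts Lemma~\ref{lem:increase}. A broken loop which meets no cell lies in one active box or in one model, and neither contains a broken loop.

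By Proposition~\ref{prop:criterion}, $(W,\lambda')$ is Weinstein. This proves Theorem~\ref{thm:main}.\qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
The first statement implies the second by Lemma~\ref{lem:growth}(\ref{g:slow}). The second implies the third, and the third implies the first by Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pinch}]
Let $g=d\lambda(\cdot,J\cdot)$. Then $\mathcal L_Xg=g(\cdot,(1+S)\cdot)$, where $S=-J\mathcal L_XJ$ is symmetric and anticommutes with $J$. Its eigenvalues are $\pm s_1,\dots,\pm s_n$, with $s_i\geq0$ and $2\sum s_i=\|\mathcal L_XJ\|_1$. The flow of $-X$ thus expands $n$-dimensional volume at infinitesimal rate at most $\frac14\|\mathcal L_XJ\|_1-\frac n2$. This is less than $1$ near the skeleton, so $\gr(\lambda)<1$.

In Example~\ref{ex:sharp}, declare the given coframe orthonormal. Then $(s_1,s_2)=(1,3)$, and each flat factor $D^*S^1$ contributes $s_i=1$. So $\|\mathcal L_XJ\|_1=2n+4$ on a domain which carries no Weinstein structure.
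\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lyap}]
For a semiflow on a compact space, the uniform growth rate of a continuous subadditive cocycle is attained as its growth rate with respect to some ergodic measure \cite{Sch}. Apply this to $\log\|\Lambda^nd\Phi^t\|$. By Theorem~\ref{thm:main}, $\gr(\lambda)\geq1$. So for some ergodic measure, the $n$ largest Lyapunov exponents of $-X$ have sum at least $1$.
\end{proof}

\end{document}
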